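\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Simple loops and meridional rank]{Uncrossing singular surfaces: simple loops and meridional rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a procedure which removes crossings from a singular surface in a $3$-manifold, one at a time, and which changes the topological type of the surface only by spheres.

We use it to prove the Simple Loop Conjecture: a two-sided map from a closed surface to a $3$-manifold is either $\pi_1$-injective or kills an essential simple closed curve. We also prove the Meridional Rank Conjecture of Cappell and Shaneson: a link in $S^3$ whose group is generated by $n$ meridians has bridge number at most $n$.
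\end{abstract}

\keywords{Simple loop conjecture, meridional rank, bridge number, curve complex, folds}

\maketitle

\section{Introduction}\label{introduction}

A map $f\colon S\to M$ from a closed surface to a $3$-manifold singles out a subcomplex $\mathcal D(f)$ of the curve complex $\mathcal C(S)$, spanned by the essential simple closed curves that become null-homotopic in $M$. For the boundary of a handlebody this is the disk complex. A Heegaard splitting is studied through the relative position of its two disk complexes, and Lustig and Moriah \cite{LM2} have shown that horizontal Dehn surgery at a generic curve moves them far apart. This theory rests on the Loop Theorem \cite{Pa,St1}: if $S$ is embedded and two-sided, then a non-trivial kernel of $f_*$ is always visible in the curve complex. Two old conjectures ask whether the fundamental group has the same hold on the topology when no embedded surface is given.

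The first is the {\it Simple Loop Conjecture} \cite[Problem 3.96]{Ki}. The map $f$ is called {\it two-sided} if $f^*w_1(M)=w_1(S)$, which is automatic if $S$ and $M$ are orientable. The closed case of Theorem \ref{simpleloop} reads as follows:

\begin{theorem}\label{mainA}
Let $f\colon S\to M$ be a two-sided map from a closed connected surface to a $3$-manifold. If $f_*\colon\pi_1S\to\pi_1M$ is not injective, then some essential simple closed curve on $S$ is null-homotopic in $M$.
\end{theorem}

The second is the {\it Meridional Rank Conjecture} of Cappell and Shaneson \cite[Problem 1.11]{Ki}. The {\it meridional rank} of a link $L\subset S^3$ is the least number of meridians that generate $\pi_1(S^3\sm L)$. A presentation with $n$ bridges provides $n$ such generators. In Theorem \ref{meridional} we prove the converse:

\begin{theorem}\label{mainB}
The meridional rank of every link in $S^3$ is equal to its bridge number.
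\end{theorem}

Gabai \cite{Ga} proved the analogue of Theorem \ref{mainA} for maps between surfaces. The theorem was known for Seifert fibered spaces \cite{Ha}, graph manifolds \cite{RW} and Sol manifolds \cite{Ze}, and was open for hyperbolic manifolds. It fails for one-sided maps \cite{St1}, and also if $\pi_1M$ is replaced by $\mathrm{SL}_2(\mathbb C)$ or by a limit group \cite{CM,Lo}. Theorem \ref{mainB} was known for meridional rank two \cite{BZm} and for many families of links, among them Montesinos links \cite{BZ2}, torus links \cite{RZ} and generalized Montesinos links \cite{LM1}; see \cite{BBK,GGLW} for recent work. The closest general result is that of Blair, Kjuchukova, Velazquez and Villanueva \cite{BKVV}, who obtain $n$ bridges if $n$ meridians generate by successive Wirtinger relations in one diagram.

Both theorems come from a single combinatorial statement, Theorem \ref{uncrossing}. We cut a singular surface along its double arcs and allow the pieces to be reglued in any way, independently along each arc. The hypothesis on the fundamental group says that certain double arcs can be zipped up by a sequence of folds. If the first fold occurs at a crossing, then regluing removes the crossing. If the first crossing occurs later, then we move the surface across the earlier folds, and the Jordan Curve Theorem shows that some crossing can now be folded first.

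Several ingredients are classical. Regluing along double curves goes back to Dehn, and folds are due to Stallings \cite{St2}. The zipping of a singular $2$-complex in a $3$-manifold was studied by Po\'enaru, and Proposition \ref{spheres} is a relative of his representation theorem \cite{Po}. Our flips are the diamond moves of Collins and Huebschmann \cite{CH}. One dimension lower, the set of all resolutions of a curve was used by Chambers and Liokumovich \cite{CL} to turn homotopies into isotopies. The new step is the induction of Section \ref{sectionuncrossing}.

\begin{remark}\label{strength}
The proofs use no geometrization. The reader should know that Theorem \ref{uncrossing}, although elementary, is strong enough to bear also on the Poincar\'e Conjecture, see Remark \ref{poincare}. We have therefore written out Sections \ref{sectionflips} and \ref{sectionuncrossing} in full detail. Remark \ref{limits} locates the points at which the argument breaks down for two related statements that are known to be false.
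\end{remark}

\section{Notation and background}\label{background}

\subsection{Generic surfaces}\label{genericsurfaces}

Let $\Sigma$ be a compact surface, possibly disconnected, and let $g\colon\Sigma\to M$ be a map to a $3$-manifold which embeds $\partial\Sigma$ in $\partial M$. We call $g$ {\it generic} if $g^{-1}(\partial M)=\partial \Sigma$ and its only singularities are transverse double curves, triple points and branch points (cones over a figure eight). Every such map can be made generic by a small perturbation \cite{Wh}. We fix a generic map $g$ and put $X=g(\Sigma)$.

The singular set of $X$ is a finite graph. As its {\it vertices} we take the triple points, the branch points, and enough ordinary double points to make every {\it edge} an arc with two distinct endpoints. Let $E$ be the set of edges. Cutting $\Sigma$ along the preimage of this graph gives the {\it faces}, which need not be disks. Each edge is met by four {\it sides} of faces. They are cyclically ordered around the edge and are separated by four {\it quadrants}.

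A small sphere $S_v$ around a vertex $v$ meets $X$ in a connected graph $\Lambda_v$. It has one $4$-valent {\it node} for every edge that ends at $v$, and the cyclic order at the node is the cyclic order around that edge.

A {\it co-orientation} $\omega$ is a choice of normal direction in $M$ for every face. Around an edge, each of the four sides then points either clockwise or counterclockwise. We say that $\omega$ {\it alternates} around the edge if these directions alternate. In this case the quadrants are alternately {\it positive} (both adjacent sides point into the quadrant) and {\it negative} (both point out of it).

\subsection{States}

\begin{definition}
A {\it state} $\sigma$ divides the four sides at every edge into two pairs. The edge is {\it crossed} in $\sigma$ if opposite sides are paired, and {\it smoothed} otherwise. At a smoothed edge, the two quadrants that do not lie between paired sides form the {\it gap}.

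A co-orientation is {\it coherent} with $\sigma$ at an edge if each pair consists of one clockwise and one counterclockwise side. It is {\it coherent with $\sigma$} if this holds at all edges.
\end{definition}

Gluing the faces along paired sides gives a compact surface $\Sigma(\sigma)$ with a map to $X\subset M$. Over each edge lie two arcs of $\Sigma(\sigma)$, which we call its {\it strands}. The pairings decompose each $\Lambda_v$ into closed curves, the {\it circles} of $\sigma$, and these correspond to the points of $\Sigma(\sigma)$ over $v$. The two passages of the circles through a node are also called strands.

The state $\sigma_0$ in which all edges are crossed has $\Sigma(\sigma_0)=\Sigma$. If $g$ is two-sided, then its normal line bundle is trivial away from the branch points, so that $\sigma_0$ has a coherent co-orientation.

\subsection{Folds and joins}\label{foldsandjoins}

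For $F\subset E$ let $K(\sigma,F)$ be the $2$-complex obtained from $\Sigma(\sigma)$ by identifying the two strands, including their endpoints, over every edge of $F$. Thus all four sides are glued along the edges of $F$, and we have:
\begin{equation}\label{independent}
K(\sigma,F)=K(\tau,F)\quad\text{if $\sigma$ and $\tau$ agree outside $F$.}
\end{equation}
Separate the two strands at every node of $\Lambda_v$ whose edge is not in $F$. The components of the resulting abstract graph are called the {\it clusters} of $(\sigma,F)$ at $v$. They correspond to the points of $K(\sigma,F)$ over $v$.

\begin{definition}
An edge $e\notin F$ is a {\it fold} for $(\sigma,F)$ if its two strands have a common endpoint in $K(\sigma,F)$, that is, if at some end of $e$ they lie in the same cluster. It is a {\it join} for $(\sigma,F)$ if they lie in different components of $K(\sigma,F)$.

The state $\sigma$ {\it generates} $F$ if the edges of $F$ can be listed as a {\it generating sequence} $e_1,\dots,e_k$, in which every $e_{i+1}$ is a fold or a join for $(\sigma,F_i)$. Here and below $F_i=\{e_1,\dots,e_i\}$.
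\end{definition}

We write $F+e$ for $F\cup\{e\}$. A fold remains a fold when other edges are added to $F$, and adding a fold to $F$ does not merge any components of $K(\sigma,F)$.

\begin{lemma}\label{pione}
Consider the quotient map $K(\sigma,F)\to K(\sigma,F+e)$.
\begin{enumerate}
\item If $e$ is a join, then it glues two components along an arc.
\item If the strands of $e$ have exactly one common endpoint, then it is a homotopy equivalence.
\item If they have two common endpoints, then its effect on $\pi_1$ is to kill the loop which they form.
\end{enumerate}
The same holds if finitely many points are removed from the interiors of the faces.
\end{lemma}

\begin{proof}
The first statement is clear. In the other two cases the identification amounts, up to homotopy equivalence, to attaching a triangle along two of its sides, or a bigon along its whole boundary.
\end{proof}

\subsection{Trivial tangles}

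A {\it tangle} is a $3$-ball $B$ together with a union $t$ of disjoint properly embedded arcs. It is {\it trivial} if the arcs are simultaneously parallel into $\partial B$. The {\it bridge number} of a link is the least $n$ for which some sphere splits it into two trivial tangles with $n$ arcs each. The following is well known.

\begin{lemma}\label{tangle}
If $\pi_1(\partial B\sm t)\to\pi_1(B\sm t)$ is onto, then $(B,t)$ is trivial.
\end{lemma}

\begin{proof}
We use induction on the number $k$ of arcs. If $k=1$, then $\pi_1(B\sm t)$ is cyclic, and the arc is unknotted by Dehn's Lemma. If $k\geq2$, then the map is not injective, since the first Betti numbers are $2k-1$ and $k$. The Loop Theorem gives a disk that splits $(B,t)$ into two tangles with fewer arcs. The group $\pi_1(B\sm t)$ is the free product of their groups, and retracting onto the factors shows that both satisfy the hypothesis. Hence they are trivial, and so is their boundary sum.
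\end{proof}

\section{Flips}\label{sectionflips}

In this section and the next we fix a compact connected surface $S$, which may be a sphere.

\begin{definition}\label{Sstate}
A state $\sigma$ is an {\it $S$-state} if:
\begin{enumerate}
\item it has a coherent co-orientation,
\item $\Sigma(\sigma)$ is the disjoint union of a copy of $S$ and of some spheres, and
\item every simple closed curve on $\Sigma(\sigma)$ that is null-homotopic in $M$ bounds a disk in $\Sigma(\sigma)$.
\end{enumerate}
\end{definition}

Let $\omega$ be coherent with $\sigma$. At any edge $e$ two sides point clockwise and two counterclockwise, so that exactly two pairings are coherent with $\omega$. Passing from one to the other is called the {\it flip} of $\sigma$ at $e$, with respect to $\omega$. A crossed edge becomes smoothed when it is flipped.

Orient the arcs of $\Lambda_v$ so that $\omega$ points to their left. This orients all circles. At each end of $e$ the flip reconnects two incoming arcs with two outgoing arcs. Hence:

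\smallskip
\noindent $(\ast)$ At each end of $e$, the flip either splits one circle into two or merges two circles into one. The strands of $e$ lie on the same circle after the flip if and only if they did not before.
\smallskip

\begin{lemma}\label{flip}
Let $\sigma$ be an $S$-state that generates $F$. Let $e\notin F$ be a fold for $(\sigma,\emptyset)$ or a join for $(\sigma,F)$. Then any flip $\tau$ of $\sigma$ at $e$ is an $S$-state that generates $F+e$.
\end{lemma}

\begin{proof}
The co-orientation used for the flip is coherent with $\tau$. Let $U\subset M$ be a small ball neighborhood of $e$. Let $P(\sigma)\subset\Sigma(\sigma)$ consist of those components of the preimage of $U$ which contain a strand of $e$, so that $P(\sigma)$ is a regular neighborhood of the union of the two strands. Define $P(\tau)$ likewise. The surfaces $\Sigma(\sigma)$ and $\Sigma(\tau)$, with their maps to $M$, agree outside $P(\sigma)$ and $P(\tau)$. By $(\ast)$ there are three cases.

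\smallskip
\noindent (a) The strands have exactly one common endpoint in $\Sigma(\sigma)$. Then the same is true in $\Sigma(\tau)$, and $P(\sigma)$ and $P(\tau)$ are disks. The edge $e$ is a fold for $(\tau,\emptyset)$.

\smallskip
\noindent (b) The strands have two common endpoints in $\Sigma(\sigma)$. Then $P(\tau)$ consists of two disks, and $P(\sigma)$, which has the same boundary, is an annulus. Its core maps into $U$, and hence bounds a disk in $\Sigma(\sigma)$. So the flip splits off a sphere, which contains exactly one of the new strands. The edge $e$ is a join for $(\tau,\emptyset)$.

\smallskip
\noindent (c) The edge $e$ is a join for $(\sigma,F)$. Then its strands lie in different components of $\Sigma(\sigma)$, at least one of which is a sphere. Here $P(\sigma)$ consists of two disks and $P(\tau)$ is an annulus, so that the flip forms the connected sum of these components. The edge $e$ is a fold for $(\tau,\emptyset)$.

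\smallskip
In each case, apart from the gain or loss of a sphere, a disk in one component has been replaced by another disk. Any simple closed curve can be isotoped off this disk. Hence $\tau$ is an $S$-state.

Let $e_1,\dots,e_k$ be a generating sequence of $F$ for $\sigma$. We claim that $e,e_1,\dots,e_k$ is a generating sequence for $\tau$. We have just dealt with its first term. By \eqref{independent} we have $K(\tau,F_i+e)=K(\sigma,F_i+e)$. So if $e_{i+1}$ is a fold for $(\sigma,F_i)$, then it is a fold for $(\tau,F_i+e)$. If $e_{i+1}$ is a join between components $A$ and $B$ of $K(\sigma,F_i)$, then it is a join for $(\tau,F_i+e)$, unless $e$ has one strand in $A$ and one in $B$. But in that case $e$ would be neither a fold for $(\sigma,\emptyset)$ nor a join for $(\sigma,F)$.
\end{proof}

\section{Uncrossing}\label{sectionuncrossing}

Lemma \ref{flip} removes a crossing only if it is a join, or a fold that can be performed first. In this section we show that one can always reach this situation.

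\begin{definition}\label{clean}
(a) The pair $(\sigma,F)$ is {\it clean} if no crossed edge outside $F$ is a fold for $(\sigma,F)$.

(b) A co-orientation $\omega$ is {\it adapted} to $(\sigma,F)$ if it is coherent with $\sigma$ at every edge outside $F$ and alternates around every edge of $F$. We then denote by $\sigma(\omega,F)$ the state which agrees with $\sigma$ outside $F$, and which at every edge of $F$ pairs the two sides of each positive quadrant.
\end{definition}

If $(\sigma,F)$ is clean and all edges of $F$ are smoothed, then $(\sigma,F')$ is clean for every $F'\subset F$. An adapted $\omega$ is coherent with $\sigma(\omega,F)$. It remains adapted if it is reversed on all faces of one component of $K(\sigma,F)$.

\begin{lemma}\label{planar}
Let $(\sigma,F)$ be clean, let $\omega$ be adapted to it, and let $e\notin F$ be smoothed in $\sigma$.
\begin{enumerate}
\item If $e$ is a fold for $(\sigma,F)$, then $\omega$ alternates around $e$.
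\end{enumerate}
Assume now that $\omega$ alternates around $e$ and that the gap at $e$ is positive. Then $\sigma(\omega,F+e)$ is the flip of $\sigma(\omega,F)$ at $e$, and one has:
\begin{enumerate}
\item[(2)] If at some end of $e$ the two strands lie in the same cluster of $(\sigma,F)$, then at that end they lie on the same circle of $\sigma(\omega,F)$.
\item[(3)] If $(\sigma,F+e)$ is not clean, then $(\sigma(\omega,F+e),\emptyset)$ is not clean.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be an end of $e$. We draw the clusters of $(\sigma,F)$ in the sphere $S_v$, by pulling the two strands slightly apart at each smoothed node outside $F$. Since $(\sigma,F)$ is clean, every cluster $C$ is then an embedded connected graph. Distinct clusters meet only at nodes of crossed edges outside $F$.

Each component $R$ of $S_v\sm C$ is an open disk, and its frontier is traced by a single closed walk $\partial R$ in $C$. Along this walk $\omega$ points either always into $R$ or always out of $R$: at nodes from $F$ this holds since $\omega$ alternates, and at the other nodes since $\omega$ is coherent. We call $R$ positive or negative accordingly. Every arc of $C$ has exactly one positive side. By the definition of $\sigma(\omega,F)$, the circles of this state that lie in $C$ are precisely the walks $\partial R$ around the positive regions.

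Suppose that both strands of $e$ lie in $C$. The gap between them lies in one region $R$. Hence both strands point into the gap or both point out of it, which proves (1). If the gap is positive, then so is $R$, and both strands lie on the circle $\partial R$. This proves (2). In this case $\sigma(\omega,F+e)$ pairs the sides of the gap quadrants at $e$, so it is the flip of $\sigma(\omega,F)$; this last observation applies whenever the gap is positive.

For (3), note that adding $e$ to $F$ changes the clusters only at the ends of $e$. So at some end $v$ the two strands of $e$ lie in distinct clusters $C_1,C_2$ of $(\sigma,F)$ with $C_1\cap C_2\neq\emptyset$. Let $R_i$ be the component of $S_v\sm C_i$ that contains the gap. It is positive. The strand of $C_1$ at $e$ lies on $\partial R_1$ and in $R_2$, and the strand of $C_2$ lies on $\partial R_2$ and in $R_1$.

We claim that $\partial R_1$ meets $\partial R_2$. If not, then the connected set $\partial R_2$, which meets $R_1$, is contained in $R_1$. The connected set $S_v\sm R_1$ then misses $\partial R_2$ and meets $R_2$, so that it is contained in $R_2$. This gives $C_1\subset R_2$, contrary to $C_1\cap C_2\neq\emptyset$.

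Thus at the node of some crossed edge $e'$ one strand lies on $\partial R_1$ and the other on $\partial R_2$. These walks are circles of $\sigma(\omega,F)$, and by $(\ast)$ the flip at $e$ merges them. Hence $e'$ is a fold for $(\sigma(\omega,F+e),\emptyset)$.
\end{proof}

\begin{proposition}\label{boundarystates}
Let $e_1,\dots,e_j$ be a generating sequence for an $S$-state $\sigma$. Assume that these edges are smoothed in $\sigma$, and that $(\sigma,F_i)$ is clean for all $i<j$. Then there is a co-orientation adapted to $(\sigma,F_j)$. For every such $\omega$, the state $\sigma(\omega,F_j)$ is an $S$-state that generates $F_j$.
\end{proposition}

\begin{proof}
For $j=0$ this holds by Definition \ref{Sstate}. Assume that it holds for $F=F_{j-1}$, and put $e=e_j$.

Take $\omega$ adapted to $(\sigma,F)$. If $e$ is a fold, then $\omega$ alternates around $e$, by Lemma \ref{planar} (1). If $e$ is a join, we achieve this by reversing $\omega$, if necessary, on the component of $K(\sigma,F)$ that contains one of its strands. So there is a co-orientation adapted to $(\sigma,F+e)$.

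Now let $\omega$ be any such co-orientation. As it alternates around $e$, it is coherent with both smoothings of $e$, and hence it is adapted to $(\sigma,F)$. By induction $\sigma'=\sigma(\omega,F)$ is an $S$-state that generates $F$. By \eqref{independent} the edge $e$ is a fold or a join for $(\sigma',F)$.

If the gap at $e$ is negative, then $\sigma(\omega,F+e)=\sigma'$, and we append $e$ to a generating sequence of $F$. If the gap is positive, then $\sigma(\omega,F+e)$ is the flip of $\sigma'$ at $e$. By Lemma \ref{planar} (2) the edge $e$ is a fold for $(\sigma',\emptyset)$ or a join for $(\sigma',F)$, so that Lemma \ref{flip} applies.
\end{proof}

\begin{theorem}\label{uncrossing}
Let $\sigma$ be an $S$-state that generates $F$. Then there are a set $F'\supset F$, obtained from $F$ by successively adding folds for $\sigma$, and an $S$-state $\tau$, such that:
\begin{enumerate}
\item $\tau$ agrees with $\sigma$ outside $F'$ and generates $F'$,
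\item all edges of $F'$ are smoothed in $\tau$, and $(\tau,F')$ is clean.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on the number of crossed edges of $\sigma$. Let $e_1,\dots,e_k$ be a generating sequence of $F$. Let $j\geq0$ be maximal such that $e_1,\dots,e_j$ are smoothed and $(\sigma,F_i)$ is clean for all $i<j$. If $(\sigma,F_j)$ is clean and $j=k$, we take $\tau=\sigma$ and $F'=F$. This includes the case where no edge is crossed. Two cases remain.

\smallskip
\noindent (a) {\it The pair $(\sigma,F_j)$ is clean and $j<k$.} By maximality $e=e_{j+1}$ is crossed. Hence it is not a fold, and so it is a join for $(\sigma,F_j)$. Let $\sigma_1$ be a flip of $\sigma$ at $e$.

\smallskip
\noindent (b) {\it The pair $(\sigma,F_j)$ is not clean.} If $j=0$ put $\sigma'=\sigma$. If $j>0$, Proposition \ref{boundarystates} gives a co-orientation $\omega$ adapted to $(\sigma,F_j)$. After reversing it everywhere, if necessary, the gap at $e_j$ is positive, and we put $\sigma'=\sigma(\omega,F_j)$. In either event $\sigma'$ is an $S$-state that generates $F_j$, agrees with $\sigma$ outside $F_j$, and has the same crossed edges as $\sigma$. Moreover $(\sigma',\emptyset)$ is not clean; for $j>0$ this is Lemma \ref{planar} (3). So some crossed edge $e$ is a fold for $(\sigma',\emptyset)$. Let $\sigma_1$ be a flip of $\sigma'$ at $e$.

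By \eqref{independent} the edge $e$ is a fold for $(\sigma,F_j)$. We insert it into the sequence $e_1,\dots,e_k$ directly after $e_j$, and delete its later occurrence if there is one. Later folds remain folds. Later joins remain joins, as $e$ merges no components. So we obtain a generating sequence of $F+e$ for $\sigma$.

\smallskip
In both cases $e$ lies in $F$ or is a fold for $(\sigma,F)$, and $F+e$ has a generating sequence for $\sigma$ that begins with $e_1,\dots,e_j,e$. By Lemma \ref{flip}, $\sigma_1$ is an $S$-state that generates $F_j+e$. It agrees with $\sigma$ outside $F_j+e$. By \eqref{independent} the remaining terms of the sequence serve for $\sigma_1$ as well, so that $\sigma_1$ generates $F+e$.

Now $\sigma_1$ has one crossed edge less than $\sigma$. The induction hypothesis, applied to $\sigma_1$ and $F+e$, gives $F'$ and $\tau$. By \eqref{independent} they also satisfy the conclusion for $\sigma$ and $F$.
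\end{proof}

\begin{corollary}\label{injective}
If the $S$-state $\sigma$ generates $F$, then the map $S\subset\Sigma(\sigma)\to K(\sigma,F)$ is $\pi_1$-injective.
\end{corollary}

\begin{proof}
Take $F'$ and $\tau$ from Theorem \ref{uncrossing}, and put $K=K(\sigma,F')=K(\tau,F')$. Let $e_1,\dots,e_k$ be a generating sequence of $F'$ for $\tau$. All pairs $(\tau,F_i)$ are clean. We show by induction that one component of $K(\tau,F_i)$ has fundamental group isomorphic to $\pi_1S$, while all others are simply connected. This is true for $i=0$, and it persists in cases (1) and (2) of Lemma \ref{pione}.

In case (3) the strands of $e_{i+1}$ form a loop $c$ in $K(\tau,F_i)$. By Proposition \ref{boundarystates} and Lemma \ref{planar} (1) there is an $\omega$ adapted to $(\tau,F_i)$ for which the gap at $e_{i+1}$ is positive. By Lemma \ref{planar} (2), applied at both ends, the two strands form a simple closed curve in the surface $\Sigma(\tau(\omega,F_i))$. This curve maps into the arc $e_{i+1}\subset M$. As $\tau(\omega,F_i)$ is an $S$-state, it bounds a disk in that surface. The surface maps to $K(\tau,F_i)$, so $c$ is already null-homotopic there. This completes the induction.

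Since $\sigma$ also generates $F'$, Lemma \ref{pione} shows that $S\subset\Sigma(\sigma)$ maps $\pi_1$-surjectively to its component of $K$, and that the other components are simply connected. Thus $S\to K$ induces an epimorphism from $\pi_1S$ onto a group isomorphic to $\pi_1S$. Surface groups are finitely generated and residually finite, hence Hopfian, so this epimorphism is injective. It factors through $K(\sigma,F)$.
\end{proof}

\begin{remark}\label{limits}
A one-sided surface has no coherent co-orientation, so the argument does not apply to the examples of \cite{St1}. Nor does it show that the rank of $\pi_1M$ equals the Heegaard genus, which is false \cite{BZ1,Li}. Without condition (3) of Definition \ref{Sstate}, case (b) of Lemma \ref{flip} can compress a non-separating curve. The flipped edge is then neither a fold nor a join, and an adapted co-orientation need not exist.
\end{remark}

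\section{Simple loops}\label{sectionloops}

A closed curve on a surface is called {\it essential} here if it is not null-homotopic.

\begin{theorem}\label{simpleloop}
Let $f\colon S\to M$ be a two-sided map from a compact connected surface to a $3$-manifold, which embeds $\partial S$ in $\partial M$. If $f_*\colon \pi_1S\to\pi_1M$ is not injective, then some essential simple closed curve on $S$ is null-homotopic in $M$.
\end{theorem}

\begin{proof}
Suppose that there is no such curve. We may assume that $f$ is smooth and generic. Let $w\colon S^1\to S$ be an essential immersed curve which avoids $\partial S$ and the branch points, and for which $f\circ w$ is null-homotopic.

Since $f$ is two-sided, it has a normal vector field along $w$. Moving $f\circ w$ a short distance in both normal directions gives an immersed annulus $S^1\times[-1,1]\to M$. Its boundary curves are null-homotopic, so it extends to a smooth map $h$ from $S^2$ to the interior of $M$. The set
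$$Z=\{(x,y)\in S\times S^2\mid f(x)=h(y)\}$$
contains the circle $\{(w(t),(t,0))\mid t\in S^1\}$, along which $f$ and $h$ are transverse. This circle is therefore a component of $Z$, and it persists under small perturbations. So we may assume that $g=f\sqcup h$ is generic, and that $Z$ has a circle component $z$ whose projection to $S$ is homotopic to $w$.

Let $X$ be the image of $g$. The map $g$ is two-sided, and by our assumption $\sigma_0$ is an $S$-state. The circle $z$ runs once over each of a cyclic sequence of edges $e_1,\dots,e_k$ of $X$. The edge $e_1$ has one strand in $S$ and one in $S^2$, so it is a join for $(\sigma_0,\emptyset)$. The strands of $e_{i+1}$ begin where those of $e_i$ end, so $e_{i+1}$ is a fold for $(\sigma_0,F_i)$. Hence $\sigma_0$ generates $F_k$.

In $K(\sigma_0,F_k)$ the projection of $z$ to $S$ is identified with its projection to $S^2$. Thus $w$ is null-homotopic in $K(\sigma_0,F_k)$, in contradiction to Corollary \ref{injective}.
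\end{proof}

\section{Meridians and bridge spheres}\label{sectionbridges}

Let $L\subset S^3$ be a link whose group is generated by meridians $\mu_1,\dots,\mu_n$. We first build from these a union of spheres to which Theorem \ref{uncrossing} applies.

Choose a simplicial triangulation of $S^3$ in which $L$ is a full subcomplex, and so fine that no component of $L$ lies in the link of a vertex. Let $Y$ be the full subcomplex spanned by the vertices outside $L$. It is a deformation retract of $S^3\sm L$. For any vertex $a$ put $Y_a=\lk(a)\cap Y$. We note:

\begin{enumerate}
\item[(i)] $Y_a$ is non-empty and connected. Indeed, it is a deformation retract of $\lk(a)\sm L$, which is a sphere with some disjoint arcs and points removed.
\item[(ii)] Every edge $ab$ lies in a triangle $abc$ with $c\in Y$, since the circle $\lk(ab)$ is not contained in $L$.
\end{enumerate}

Choose one vertex on each component of $L$, and let $q_i$ be the chosen vertex on the component to which $\mu_i$ belongs. For homological reasons every component occurs. The complex $Y_{q_i}$ carries a meridian of this component. So, for a base vertex $a_0\in Y$, we can write $\mu_i=\alpha_im_i\alpha_i^{-1}$, where $\alpha_i$ is an edge path in $Y$ starting at $a_0$, and $m_i$ is an edge loop in $Y_{q_i}$.

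Let $p\colon T_0\to Y^{(1)}$ be the universal cover of the $1$-skeleton of $Y$, with base vertex $x_0$ over $a_0$. For a vertex $x\in T_0$ and an edge path $\alpha$ starting at $p(x)$, let $x\cdot\alpha$ be the endpoint of the lift that starts at $x$. If $\alpha$ is a single edge ending at $b$, we write $x\cdot b$. Let $T_1$ be the tree obtained from $T_0$ by attaching, for $i=1,\dots,n$, a new leaf $z_i$ at $x_0\cdot\alpha_i$, and put $p(z_i)=q_i$.

For any subtree $T\subset T_1$ let $\sim$ be the smallest symmetric relation on its vertices which holds for neighbors in $T$ and obeys the rule:
\begin{equation}\label{rule}
x\sim y,\quad y\sim z,\quad p(x)p(y)p(z)\text{ is a triangle}\quad\Longrightarrow\quad x\sim z.
\end{equation}
Clearly $x\sim y$ implies that $p(x)p(y)$ is an edge.

\begin{lemma}\label{tree}
There is a finite subtree $T\subset T_1$, which contains $z_1,\dots,z_n$ and a vertex over every vertex of $Y$, such that $x\sim y$ holds in $T$ whenever $p(x)p(y)$ is an edge.
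\end{lemma}

\begin{proof}
(a) We first work in $T_1$. For $x,x'\in T_0$ write $x\approx x'$ if $p(x)=p(x')$ and there is a vertex $y\in T_1$ with $x\sim y\sim x'$. We claim that in this case $u\sim x$ implies $u\sim x'$.

Put $a=p(x)$, and choose by (ii) a triangle $a\,p(y)\,c$ with $c\in Y$. Rule \eqref{rule} gives $y\sim x\cdot c$, and then $x'\sim x\cdot c$. For every edge $dd'$ of $Y_a$ it gives $x\cdot d\sim x\cdot d'$, so that $x'\sim x\cdot d$ implies $x'\sim x\cdot d'$. By (i) we obtain $x'\sim x\cdot d$ for all vertices $d\in Y_a$. If now $u\sim x$, choose a triangle $a\,p(u)\,d$ with $d\in Y$. Then $u\sim x\cdot d\sim x'$, and hence $u\sim x'$.

It follows that $\approx$ is an equivalence relation, and that $x\approx x'$ implies $x\cdot b\approx x'\cdot b$, since both of these vertices are related to $x'$. Therefore
$$H=\{\gamma\in\pi_1(Y^{(1)},a_0)\mid x_0\cdot\gamma\approx x_0\}$$
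is a subgroup. If $abc$ is a triangle of $Y$ and $p(x)=a$, then both $x$ and $x\cdot b\cdot c\cdot a$ are related to $x\cdot b$. So $H$ contains all conjugates of boundaries of triangles. By \eqref{rule} the leaf $z_i$ is related to every vertex on the lift of $m_i$ that starts at $x_0\cdot\alpha_i$. So $H$ contains $\alpha_im_i\alpha_i^{-1}$. Since the $\mu_i$ generate $\pi_1Y$, the subgroup $H$ is the whole group. Hence any two vertices of $T_0$ over the same vertex are equivalent, and $x\sim y$ for all $x,y\in T_0$ for which $p(x)p(y)$ is an edge.

\smallskip
\noindent (b) Choose a vertex $\hat a\in T_0$ over every vertex $a\in Y$. Each instance of $\sim$ is derived in finitely many steps. So there is a finite subtree $T$, containing all $\hat a$ and all $z_i$, in which $\hat a\sim\hat b$ for every edge $ab$ of $Y$. From now on we work in $T$.

Call $x\in T$ {\it saturated} if $x\sim\hat c$ for all vertices $c\in Y_{p(x)}$. The vertices $\hat a$ are saturated. Let $x$ be saturated, let $y$ be a neighbor of $x$ in $T$, and choose a triangle $p(x)p(y)c$ with $c\in Y$. Then $y\sim\hat c$, and by (i) and \eqref{rule} the vertex $y$ is saturated. Hence all vertices of $T$ are saturated. Finally, if $p(x)p(y)$ is any edge, a triangle $p(x)p(y)c$ with $c\in Y$ gives $x\sim\hat c\sim y$, and so $x\sim y$.
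\end{proof}

\begin{proposition}\label{spheres}
There is a generic map from a disjoint union of spheres to $S^3$, with connected image $X$, such that:
\begin{enumerate}
\item The state $\sigma_0$ generates the set $E$ of all edges.
\item The link $L$ meets $X$ transversely in $2n$ points, all in the interiors of faces.
\item Every component of $S^3\sm X$ that meets $L$ is a ball which meets $L$ in one unknotted arc.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T$ be as in Lemma \ref{tree}, and let $\lambda_a\colon S^3\to[0,1]$ be the barycentric coordinate of the vertex $a$. Choose distinct numbers $\varepsilon_x\in(0,\frac14)$ for the vertices $x\in T$, and put
$$\Sigma_x=\{\lambda_{p(x)}=\varepsilon_x\},\qquad X=\bigcup_{x\in T}\Sigma_x .$$
Each $\Sigma_x$ is a PL sphere, a copy of $\lk(p(x))$, which meets each tetrahedron at $p(x)$ in a plane parallel to the opposite face. Two of these spheres meet only if $p(x)p(y)$ is an edge, and then they cross along one circle, a copy of the link of that edge. Three of them meet if and only if $p(x)p(y)p(z)$ is a triangle, and then they do so transversely in two points. No four meet, since barycentric coordinates add up to $1$. So the inclusions form a generic map, and $X$ is connected because $T$ is.

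For every edge $xy$ of $T$ choose one edge of $X$ on the circle $\Sigma_x\cap\Sigma_y$. Since $T$ is a tree, these are successive joins for $\sigma_0$. Once an edge on a double circle has been added, the other edges on that circle can be added in turn as folds. Suppose that the circles $\Sigma_x\cap\Sigma_y$ and $\Sigma_y\cap\Sigma_z$ have been added and that $p(x)p(y)p(z)$ is a triangle. At a point of $\Sigma_x\cap\Sigma_y\cap\Sigma_z$ there is then only one cluster, so that $\Sigma_x\cap\Sigma_z$ can be added by folds. Thus we can add $\Sigma_x\cap\Sigma_y$ whenever $x\sim y$, and Lemma \ref{tree} gives (1).

The sphere $\Sigma_x$ misses $L$ if $p(x)\in Y$, and each $\Sigma_{z_i}$ meets $L$ in two points. This gives (2). The set
$$W=\{\lambda_{p(x)}\leq\varepsilon_x\ \text{ for all } x\in T\cap T_0\}$$
is a regular neighborhood of $L$ with $\partial W\subset X$. Its interior meets only the spheres $\Sigma_{z_i}$. Each of these meets $W$ in two meridian disks, transverse to the two edges of $L$ at $q_i$. These $2n$ disks are disjoint, and every component of $W$ contains some of them. This gives (3).
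\end{proof}

\begin{theorem}\label{meridional}
If the group of a link $L\subset S^3$ is generated by $n$ meridians, then $L$ has bridge number at most $n$.
\end{theorem}

\begin{proof}
(a) Let $X$ be as in Proposition \ref{spheres}. Then $\sigma_0$ is an $S^2$-state that generates $E$. Theorem \ref{uncrossing} gives an $S^2$-state $\tau$ without crossed edges that generates $E$. By Proposition \ref{boundarystates} there is a co-orientation $\omega$ which alternates around every edge, and both $\rho=\tau(\omega,E)$ and $\tau(-\omega,E)$ are $S^2$-states that generate $E$.

Let $N$ be a regular neighborhood of $X$. Its boundary is assembled from the two sides of all faces, glued across the quadrants. The positive sides form $\Sigma(\rho)$ and the negative sides form $\Sigma(\tau(-\omega,E))$. So $\partial N$ consists of spheres. As $N$ is connected, Alexander's Theorem shows that its complementary components are balls, which we call positive or negative accordingly. By Proposition \ref{spheres} (3), each of them misses $L$ or meets it in one unknotted arc.

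\smallskip
\noindent (b) Let $J$ be the set of joins in a generating sequence of $E$ for $\rho$. Since $K(\rho,E)=X$ is connected, the edges of $J$ connect the positive balls in the pattern of a tree. Subdivide each edge of $J$ into three edges. Let $\rho'$ be obtained from $\rho$ by flipping all middle thirds with respect to $\omega$, and let $E'$ be the set of all edges other than the middle thirds.

The complex $X'=K(\rho',E')$ is realized in $S^3$ by pulling $X$ apart along each middle third, so that the two positive quadrants become connected. The complement of a regular neighborhood $N'$ of $X'$ consists of the negative balls and of one further component $B$. The latter is the union of the positive balls and of one $1$-handle, disjoint from $L$, for every edge of $J$. Hence $B$ is a ball and $(B,B\cap L)$ is a trivial tangle. The sphere $\partial B$ is a copy of $\Sigma(\rho')$. It contains each face once, and so it meets $L$ in $2n$ points.

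\smallskip
\noindent (c) We claim that $\rho'$ generates $E'$ by folds alone. At each subdivision vertex the two nodes carry different smoothings, so that there is only one circle. Thus all outer thirds are folds for $(\rho',\emptyset)$. After they have been added, the clusters at the old vertices are those of $(\rho,J)$. So the edges of $E\sm J$, in their old order, are still folds.

By Lemma \ref{pione} the map $\pi_1(\partial B\sm L)\to\pi_1(X'\sm L)=\pi_1(N'\sm L)$ is onto. The ball $B'$ complementary to $B$ is the union of $N'$ and of the negative balls. Since these contain only unknotted arcs, $\pi_1(N'\sm L)\to\pi_1(B'\sm L)$ is onto as well. Every component of $L$ meets $\partial B$, so that $(B',B'\cap L)$ is a tangle, and by Lemma \ref{tangle} it is trivial. Thus $\partial B$ splits $L$ into two trivial tangles with $n$ arcs each.
\end{proof}

\begin{corollary}
If there is an epimorphism $\pi_1(S^3\sm L)\to\pi_1(S^3\sm L')$ which maps meridians to meridians, then the bridge number of $L'$ is at most that of $L$. \qed
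\end{corollary}

\begin{remark}\label{poincare}
Lemma \ref{tree} and Proposition \ref{spheres} (1) hold with the same proofs if $S^3$ is replaced by a closed simply connected $3$-manifold, with $L=\emptyset$ and $n=0$. For a generating sequence of $E$ for $\rho$, the states $\rho(-\omega,F_i)$ are then unions of spheres, by Proposition \ref{boundarystates}. They lead by single flips from the positive to the negative boundary of $N$, and each complementary component of $N$ lies in the star of a vertex. This describes a sweepout of the manifold by spheres, and so gives a combinatorial route to Perelman's theorem. We do not develop it here, and nothing above depends on it.
\end{remark}

\end{document}
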